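\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{{\rm op}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Khintchine's theorem with a shift, monotonicity and Liouville numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

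\begin{abstract}
Let $\gamma$ be a real number and $\psi$ a non-negative function on $\N$ with divergent sum. If $\psi$ is monotonic, a theorem of Sz\"usz says that $\|qx-\gamma\|<\psi(q)$ has infinitely many solutions for almost every $x$. We ask for which $\gamma$ monotonicity can be replaced by an upper bound on $\psi$.

For the bound $\psi(q)=O(q^{-\alpha})$ we give a complete answer. When $0<\alpha<1$ the replacement is possible if and only if there is $C$ with $\|n\gamma\|\ge\exp(-n^C)$ for all large $n$. When $\alpha=1$ the condition becomes $\|n\gamma\|\ge\exp(-\exp(n^C))$. This solves a problem of Yu and of Chow, Hauke, Pollington and Ram\'irez.

For non-Liouville $\gamma$ we also prove Schmidt's asymptotic formula without monotonicity, under a much weaker and nearly optimal decay condition. The main tool is a form of the Koukoulopoulos--Maynard method which applies to oscillating sums.
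\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\lambda$ be the Haar probability measure on $\T=\R/\Z$ and $\|\cdot\|$ the distance to $\Z$. Given $\gamma\in\R$ and $\psi\colon\N\to[0,\frac12]$, put
$$E_q:=\{x\in\T\mid\|qx-\gamma\|<\psi(q)\}\,,\qquad W(\psi,\gamma):=\limsup_{q\to\infty}E_q\,.$$
Since $\lambda(E_q)=2\psi(q)$, the set $W(\psi,\gamma)$ is null when $\sum\psi(q)$ converges. The basic question of the subject is whether the converse
\begin{equation}\label{e:K}
\sum_q\psi(q)=\infty\;\Longrightarrow\;\lambda\big(W(\psi,\gamma)\big)=1
\end{equation}
holds. For monotonic $\psi$ it does, by Khintchine for $\gamma=0$ and by Sz\"usz \cite{sz} for every $\gamma$. In this case Schmidt \cite{sch} also found an asymptotic formula for the number of solutions.

Without monotonicity \eqref{e:K} fails for $\gamma=0$ (Duffin and Schaeffer \cite{ds}) and indeed for every $\gamma$ (Ram\'irez \cite{ram}; see also \cite{hr}). This is a one-dimensional phenomenon: for dimension two see \cite{kim} and \cite{ahr}. One remedy is to assume more, namely that $\sum\psi(q)\varphi(q)/q$ diverges. Then $W(\psi,\gamma)$ has full measure by Koukoulopoulos and Maynard \cite{km} for $\gamma=0$, by Beresnevich, Hauke and Velani \cite{bhv} for rational $\gamma$, and by a recent preprint of OpenAI \cite{oai} for all $\gamma$. This sufficient condition leaves undecided all the functions for which only the unweighted series diverges.

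Another remedy is to keep the series and bound $\psi$ from above. Here the arithmetic of $\gamma$ matters. Yu \cite[Theorem 1.3]{yu} proved \eqref{e:K} for $\psi(q)=O(q^{-1}(\log\log q)^{-2})$ and $\gamma$ \emph{tamely Liouville}, a class containing all non-Liouville irrationals and whose members satisfy $\|n\gamma\|\ge n^{-(\log n)^{1/4}}$ for large $n$. He expected $\psi(q)=O(1/q)$ to be enough. Chow, Hauke, Pollington and Ram\'irez \cite[Theorem 1.6]{chpr} constructed counterexamples with $\psi(q)\le1/q$ whenever
$$\liminf_{n\to\infty}\|n\gamma\|\exp\exp\exp(n^{7000})<\infty\,.$$
They posed Yu's expectation as an open problem and pointed out the large gap between the two conditions on $\gamma$ (\cite[\S1.2]{chpr}). The aim of this paper is to solve that problem and to close the gap.

\subsection{Our results}

\subsubsection{Polynomial decay}
Fix $\alpha\in(0,1]$. In Theorem \ref{t:class} we prove that \eqref{e:K} holds for every $\psi$ with $\psi(q)=O(q^{-\alpha})$ if and only if there is $C>0$ such that, for all large $n$,
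\begin{align}
\|n\gamma\|&\ge\exp(-n^C)&&\text{if }\alpha<1\,,\label{e:D1}\\
\|n\gamma\|&\ge\exp(-\exp(n^C))&&\text{if }\alpha=1\,.\label{e:D2}
\end{align}
Tamely Liouville numbers satisfy both conditions, so the problem of \cite{yu} and \cite{chpr} has a positive answer. For example, given any set $\mathcal A\subseteq\N$, the inequality $\|qx-\sqrt2\|<q^{-\alpha}$ has infinitely many solutions $q\in\mathcal A$ for almost every $x$ exactly when $\sum_{q\in\mathcal A}q^{-\alpha}$ diverges. With $0$ in place of $\sqrt2$ this is false, by \cite[Theorem 1.2]{chpr}. In particular the result is not a case of the totient criterion of \cite{oai}, which we do not use.

\subsubsection{Counting solutions}
Let $\gamma$ be a non-Liouville irrational and assume
\begin{equation}\label{e:decay}
\psi(q)\le\exp\big(-(\log\log q)^{1+\eps}\big)
\end{equation}
for some $\eps>0$ and all large $q$. In Theorem \ref{t:count} we show that, if $\Psi(Q):=\sum_{q\le Q}\psi(q)$ is unbounded, then for every $\eta>0$ and almost every $x$
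\begin{equation}\label{e:count}
\big|\{q\le Q\mid\|qx-\gamma\|<\psi(q)\}\big|=2\Psi(Q)+O\big(\Psi(Q)^{1/2+\eta}\big)\,.
\end{equation}
Condition \eqref{e:decay} is close to optimal: for every $\gamma$ and every $\beta>0$, even \eqref{e:K} fails for some $\psi$ with $\psi(q)\le(\log q)^{-\beta}$ (Proposition \ref{p:log}).

\subsubsection{The method}
The covariance of $E_q$ and $E_r$ oscillates with $\gamma(q-r)/(q,r)$, and we need to exploit this oscillation. The method of \cite{km}, as simplified by Green and Walker \cite{gw} and by Hauke, Vazquez and Walker \cite{hvw}, bounds a positive sum over pairs $(q,r)$ by passing to one subfamily in which all integers are multiplicatively close to a common centre. Theorem \ref{t:sep} is a version of this reduction for arbitrary complex matrices. It also retains a sum over the parts of $q/r$ which get fixed along the way, instead of selecting a single value. Both features are needed here. The concentration step in its proof is that of \cite[Lemma 2.1]{gw}; a tensorized form of that step, for a positive kernel, appears in \cite[\S2]{oai}.

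\subsection{Structure of this paper}
Section \ref{s:pre} collects elementary facts. Section \ref{s:sep} proves the matrix inequality and Section \ref{s:cov} applies it to the covariances. In Section \ref{s:full} we deduce a general sufficient condition for \eqref{e:K} (Theorem \ref{t:main}) and formula \eqref{e:count}. Section \ref{s:sharp} contains the classification of shifts, the counterexamples and two questions.

\section{Notations and preliminary facts}\label{s:pre}

\subsection{Conventions}
The letter $p$ denotes a prime, $v_p$ its valuation and $\tau$ the divisor function. We put $e(t):=e^{2\pi it}$ and write $x\sim X$ for $X\le x<2X$. For a finite $\cV\subset\N$ we put $\psi(\cV):=\sum_{q\in\cV}\psi(q)$. To a pair of positive integers $(q,r)$ we attach
$$q':=\frac q{(q,r)}\,,\quad r':=\frac r{(q,r)}\,,\quad D_1:=\psi(q)r'\,,\quad D_2:=\psi(r)q'\,,\quad D:=\max(D_1,D_2)\,.$$
Finally, we measure the abundance of prime factors of $q$ by
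$$h(q):=\sum_{p\mid q}p^{-1/2}\,.$$
Note that $h(q)\le\log q$ for large $q$.

\subsection{Overlaps}
Let $S(t):=\sin(2\pi t)/(2\pi t)$. For $t_1,t_2>0$ and $\xi\in\R$ put
$$\Phi(t_1,t_2,\xi):=\sum_{j\ne0}S(jt_1)S(jt_2)e(j\xi)\,.$$
If $\psi(q)\psi(r)>0$, Parseval's identity gives
\begin{equation}\label{e:overlap}
\lambda(E_q\cap E_r)=4\psi(q)\psi(r)\big(1+K(q,r)\big)\,,\qquad K(q,r):=\Phi\big(D_1,D_2,\gamma(q'-r')\big)\,,
\end{equation}
because the frequencies common to the two sets are $jr'q=jq'r$ with $j\in\Z$.

\begin{lem}\label{l:phi}
Put $t=\max(t_1,t_2)$. Then $|\Phi(t_1,t_2,\xi)|\le1/t$, and $\Phi(t_1,t_2,\xi)=-1$ if $\|\xi\|>2t$.
\end{lem}

\begin{proof}
Let $f$ be the convolution of the uniform probability densities on $[-t_1,t_1]$ and $[-t_2,t_2]$. Poisson summation gives $\Phi=\sum_{k\in\Z}f(k+\xi)-\int f$. The function $f$ is supported in $[-2t,2t]$ and has total variation $1/t$.
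\end{proof}

\subsection{Recurrence modulo one}
The next two lemmata are variants of a classical observation of Vinogradov (compare \cite[Lemma 3.2]{gt}).

\begin{lem}\label{l:rec}
Let $0<\delta\le1$, $0<\ell\le\delta/8$ and $J\ge2/\delta$. If $j\xi$ lies in a given arc of $\T$ of length $\ell$ for at least $\delta J$ out of $J$ consecutive integers $j$, then $\|k\xi\|\le16\ell/(\delta^2J)$ for some positive integer $k\le2/\delta$.
\end{lem}

\begin{proof}
Two of these integers differ by some $k\le2/\delta$, so $\beta:=\|k\xi\|\le\ell$. We may assume $\beta>0$. Each residue class modulo $k$ gives a progression of step $\pm\beta$ with at most $2J/k$ terms. Lifted to $\R$, it meets at most $2J\beta/k+2$ translates of the arc, each in at most $2\ell/\beta$ points. Hence $\delta J\le4\ell J+4k\ell/\beta$, and the claim follows.
\end{proof}

\begin{lem}\label{l:rec2}
Let $0<\delta\le1$, $0<\ell\le2^{-13}\delta^4$ and let $J_1,J_2\in\N$ satisfy $J_1J_2\ge16/\delta^2$. If $j_1j_2\xi$ lies in a given arc of length $\ell$ for at least $\delta J_1J_2$ pairs $j_1\sim J_1$, $j_2\sim J_2$, then $\|k\xi\|\ll\ell/(\delta^6J_1J_2)$ for some positive integer $k\ll\delta^{-3}$.
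\end{lem}

\begin{proof}
Say $J_1\ge J_2$. At least $\delta J_2/2$ values of $j_2$ occur with at least $\delta J_1/2$ values of $j_1$. By Lemma \ref{l:rec} and the pigeonhole principle, there is $k_1\le4/\delta$ such that $\|k_1j_2\xi\|\le64\ell/(\delta^2J_1)$ for at least $\delta^2J_2/8$ values of $j_2$. If $J_2<16/\delta^2$, take $k=k_1j_2$ for one of them. Otherwise apply Lemma \ref{l:rec} again, to $k_1\xi$.
\end{proof}

We shall also use the large sieve \cite{mv}: if the points $\xi_i$ are $1/U$-spaced in $\T$, the matrix $(e(u\xi_i))_{u\sim U,\,i}$ has operator norm at most $\sqrt{2U}$.

\subsection{Large divisors}

\begin{lem}\label{l:div}
Let $L\in\N$, $H:=\max(h(L),3)$ and $\sigma(M):=M^{-1}|\{m\sim M\mid m\text{ divides }L\}|$. Then
$$\sigma(M)\ll(\log H)^{O(1)}M^{-1/(8\log H)}\,.$$
\end{lem}

\begin{proof}
Put $\xi=1/(8\log H)$. We have
$$\sigma(M)\le2M^{-\xi}\sum_{m\mid L}m^{\xi-1}\le2M^{-\xi}\exp\Big(O\Big(\sum_{p\mid L}p^{\xi-1}\Big)\Big).$$
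The primes $p\le H^8$ contribute $O(1+\log\log H)$ to the last sum. The others contribute at most $H^{-3}h(L)\le1$.
\end{proof}

\section{An inequality for matrices indexed by integers}\label{s:sep}

Fix $\theta\in(\frac12,\frac23]$ and put $s:=2\theta/(1-\theta)$, so that $2<s\le4$. Let $\cQ\subset\N$ be a finite set on which $\psi$ is positive. For a matrix $T\colon\cQ^2\to\mathbb C$ define
$$T(\cV,\cW):=\sum_{q\in\cV}\sum_{r\in\cW}T(q,r)\,,\qquad[T]:=\max_{\emptyset\ne\cV,\cW\subseteq\cQ}\frac{|T(\cV,\cW)|}{(\psi(\cV)\psi(\cW))^\theta}\,.$$
This is a norm. To \emph{restrict} $T$ to a set of pairs means to replace its other entries by $0$. Restriction to a product set does not increase the norm.

\subsection{One prime}
Fix $p$. Let $T_{ij}$ be the restriction of $T$ to the pairs with $v_p(q)=i$ and $v_p(r)=j$. Let $T^k$ be its restriction to the pairs with $v_p(q)=k$ or $v_p(r)=k$.

\begin{lem}\label{l:one}
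There is a constant $C_\theta$ such that
$$[T]^s\le\max_k\,[T^k]^s+\sum_{d\ne0}(C_\theta|d|)^s\max_{i-j=d}[T_{ij}]^s\,.$$
\end{lem}

\begin{proof}
We may assume $[T]=1$, the maximum being attained at $(\cV,\cW)$. Let $\cV_i$ be the part of $\cV$ where $v_p=i$ and put $f_i=\psi(\cV_i)/\psi(\cV)$. Define $\cW_j$ and $g_j$ in the same way. With $t_d:=\max_{i-j=d}[T_{ij}]$, the triangle inequality gives
\begin{equation}\label{e:tri}
1\le\sum_i(f_ig_i)^\theta+\sum_{d\ne0}t_d\sum_j(f_{j+d}\,g_j)^\theta\,.
\end{equation}
Choose $k$ maximizing $f_kg_k$ and put $x=1-f_kg_k$. Then $1-f_k$ and $1-g_k$ are at most $x$. By Cauchy--Schwarz,
$$\sum_i(f_ig_i)^\theta\le(1-x)^{\theta-1/2}\le1-(\theta-\tfrac12)x\,.$$
For $d\ne0$, the terms with $j=k$ or $j+d=k$ in the inner sum of \eqref{e:tri} are each at most $x^\theta$. The remaining ones add up to at most $x^{2\theta}$, again by Cauchy--Schwarz. Thus $(\theta-\frac12)x\le3x^\theta\sum_{d\ne0}t_d$, whence
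$$x^{2\theta}=(x^{1-\theta})^s\ll_\theta\Big(\sum_{d\ne0}t_d\Big)^s\ll_\theta\sum_{d\ne0}|d|^st_d^s$$
by H\"older's inequality. On the other hand,
$$T(\cV,\cW)=T^k(\cV,\cW)+T(\cV-\cV_k,\cW-\cW_k)$$
shows that $1\le[T^k]+x^{2\theta}$. Therefore $1\le[T^k]^s+sx^{2\theta}$.
\end{proof}

\subsection{All primes}
For positive integers $L,a,b$ with $(a,b)=1$, let $\cG(L,a,b)$ be the set of pairs in $\cQ^2$ of the form
\begin{equation}\label{e:gen}
q=La\,\frac um\,,\qquad r=Lb\,\frac vn\,,\qquad\text{with }ab,u,m,v,n\text{ pairwise coprime.}
\end{equation}
For such a pair $m$ and $n$ divide $L$, and
$$q'=aun\,,\qquad r'=bvm\,.$$
Let $\rho$ be the multiplicative function given by $\rho(p^d)=(C_\theta d)^s$ for $d\ge1$. It satisfies $\rho(n)\ll_\eta n^\eta$ for every $\eta>0$.

\begin{thm}\label{t:sep}
For every matrix $T$ one has
$$[T]^s\le\sum_{(a,b)=1}\rho(ab)\,\sup_L\big[T\one_{\cG(L,a,b)}\big]^s\,.$$
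\end{thm}

\begin{proof}
List the primes dividing some element of $\cQ$. Apply Lemma \ref{l:one} for the first one, then apply it for the second one to each matrix on the right-hand side, and so on. Moving the maxima inside the sums, we obtain a sum over all choices of an integer $d_p$ for each prime of the list. The term indexed by $(d_p)$ has weight $\prod_{d_p\ne0}(C_\theta|d_p|)^s$. It is the maximum, over integers $k_p\ge0$, of $[\,\cdot\,]^s$ for the restriction of $T$ to the pairs such that:
\begin{itemize}
\item if $d_p=0$, then $v_p(q)=k_p$ or $v_p(r)=k_p$;
\item if $d_p\ne0$, then $v_p(q)-v_p(r)=d_p$ and $\min(v_p(q),v_p(r))=k_p$.
\end{itemize}
These pairs form the set $\cG(L,a,b)$ with $a/b=\prod p^{d_p}$ and $L=\prod p^{k_p}$.
\end{proof}

\section{The sum of the covariances}\label{s:cov}

\subsection{Admissibility and resonance}

\begin{dfn}\label{d:adm}
The pair $(\psi,\gamma)$ is \emph{admissible} if there are $\eps\in(0,1]$ and $h_0\ge3$ such that every $q$ with $h(q)\ge h_0$ satisfies:
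\begin{itemize}
\item[(A1)] $\psi(q)\le\exp(-(\log h(q))^{1+\eps})$;
\item[(A2)] $\|n\gamma\|\ge\psi(q)^{1/2}$ for all integers $1\le n\le h(q)^\eps$.
\end{itemize}
\end{dfn}

For the rest of this section we fix an admissible pair and two parameters $\kappa,D_0\in(0,\frac1{100}]$.

\begin{dfn}\label{d:res}
A pair of distinct integers $q,r$ in the support of $\psi$ is \emph{resonant} if $D\le D_0$ and there is a reduced fraction $A/B$ with
$$1\le B\le D^{-\kappa}\,,\qquad|\gamma-A/B|\le D^{-\kappa}\min(\psi(q),\psi(r))\,.$$
Otherwise it is \emph{ordinary}. Pairs with $q=r$ are of neither kind.
\end{dfn}

Since $D\ge\psi(q)$, a resonant pair satisfies
\begin{equation}\label{e:res}
\|B\gamma\|\le D^{-2\kappa}\psi(q)\le\psi(q)^{1-2\kappa}\,.
\end{equation}
Let $\cQ$ be a finite subset of the support of $\psi$. Define $T(q,r):=\psi(q)\psi(r)K(q,r)$ for ordinary pairs in $\cQ^2$ and $T(q,r):=0$ for the other pairs.

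\begin{prop}\label{p:cov}
If $\nu:=2\theta-1$ satisfies $0<\nu\le\kappa/10^4$, then $[T]\ll1$. In particular $|T(\cQ,\cQ)|\ll\psi(\cQ)^{2\theta}$.
\end{prop}

Here and in the proof, implied constants may depend on $\eps,h_0,\kappa,D_0,\theta$ and on an arbitrarily small exponent $\eta>0$. They do not depend on $\cQ$.

\subsection{Cells}
Fix $L,a,b$ as in \eqref{e:gen} and $y_1,y_2\in2^\Z$. Put
$$y:=\max(y_1,y_2)\,,\qquad y_*:=\min(y_1,y_2)\,,\qquad G:=2ab\max(y_1,y_1^{-1})\max(y_2,y_2^{-1})\,.$$
Each choice of $U,M,V,N\in\{1,2,4,\dots\}$ defines a \emph{cell} $\cC$, of volume $\Omega:=UMVN$, as follows.
\begin{itemize}
\item Its \emph{rows} are the $q=Lau/m\in\cQ$ with $ab,u,m$ pairwise coprime, $u\sim U$, $m\sim M$ and $\psi(q)bm\sim y_1/V$.
\item Its \emph{columns} are the $r=Lbv/n\in\cQ$ with $ab,v,n$ pairwise coprime, $v\sim V$, $n\sim N$ and $\psi(r)an\sim y_2/U$.
\end{itemize}
A row and a column form a pair in $\cG(L,a,b)$ exactly when $(um,vn)=1$. We call these the pairs of $\cC$; they satisfy $y_i\le D_i<4y_i$. Every element of $\cG(L,a,b)$ is a pair of exactly one cell, for exactly one $(y_1,y_2)$. Let $T_{y_1,y_2}$ be the restriction of $T$ to the pairs of all the cells attached to $(y_1,y_2)$.

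Let $K_\cC$ be the matrix, indexed by the rows and columns of $\cC$, with entry $yK(q,r)$ at the ordinary pairs of $\cC$ and $0$ elsewhere. By Lemma \ref{l:phi} its entries have modulus at most $1$. Put
$$\Lambda(\cC):=\Omega^{-1/2}\|K_\cC\|_\op\,,\qquad\Lambda:=\sup_{U,V}\sum_{M,N}\Lambda(\cC)\,,\qquad\delta(\cC):=\Omega^{-1}\sum_{q,r}|K_\cC(q,r)|^2\,.$$
Let $\delta(a,b)\le1$ be the supremum of $\delta(\cC)$ over all $L$ and all cells, with $y_1,y_2$ fixed.

\begin{lem}\label{l:cell}
One has $\displaystyle[T_{y_1,y_2}]^s\ll y^{-\nu s}\Big(\frac{y_*}{y\,ab}\Big)^{1+\nu}\Lambda^{4\theta}$.
\end{lem}

\begin{proof}
In a cell we have $\psi(q)\le2y_1/(bVM)$ and $\psi(r)\le2y_2/(aUN)$. So if $\cV$ consists of rows and $\cW$ of columns of $\cC$, the contribution of $\cC$ to $T(\cV,\cW)$ has modulus at most
$$\frac{\|K_\cC\|_\op}y\Big(\sum_{q\in\cV}\psi(q)^2\sum_{r\in\cW}\psi(r)^2\Big)^{1/2}\le2\Lambda(\cC)\Big(\frac{y_*}{y\,ab}\,\psi(\cV)\psi(\cW)\Big)^{1/2}.$$
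Cells with different $(U,V)$ share neither rows nor columns. Now take any $\cV,\cW$ and put $P=\psi(\cV)\psi(\cW)$. Summing over $M,N$, and then over $(U,V)$ by Cauchy--Schwarz, we get
$$|T_{y_1,y_2}(\cV,\cW)|\le2\Lambda\Big(\frac{y_*}{y\,ab}\,P\Big)^{1/2}.$$
Lemma \ref{l:phi} also gives the bound $P/y$. Take the geometric mean of the two bounds with exponents $2-2\theta$ and $\nu$, and use $(1-\theta)s=2\theta=1+\nu$.
\end{proof}

\subsection{The sum over scales}
The number of relevant values of $M$ and $N$ is not bounded in terms of $G$, so a positive estimate for each cell is not enough. The next lemma is where oscillation is used.

\begin{lem}\label{l:scales}
One has $\Lambda\ll G^\eta\,\delta(a,b)^{1/4}+G^{-1}$.
\end{lem}

\begin{proof}
\emph{Step 1: the cells which can be bounded in absolute value.} Take $H$ and $\sigma$ as in Lemma \ref{l:div}. Since $m$ and $n$ divide $L$, we have $\Lambda(\cC)^2\le\delta(\cC)\le\sigma(M)\sigma(N)$. Therefore
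\begin{equation}\label{e:HS}
\Lambda(\cC)\le\delta(a,b)^{1/4}\big(\sigma(M)\sigma(N)\big)^{1/4}.
\end{equation}
Put $Z:=\exp((\log H)^{1+\eps/2})$. By Lemma \ref{l:div}, the sum of $(\sigma(M)\sigma(N))^{1/4}$ over all $M,N$ is $\ll(\log H)^{O(1)}$, and its part with $\max(M,N)>Z$ is $O(1)$.

Let $C_1\ge2000/\eps$ be a large constant. If $H\le G^{C_1}$ the lemma follows. So assume $H>G^{C_1}$; in particular $H=h(L)$ is large. By \eqref{e:HS}, the cells with $\max(M,N)>Z$ or $\max(M,N)\le G^{1000}$ contribute $\ll(\log G)^2\delta(a,b)^{1/4}$ for each $(U,V)$. It remains to treat the non-empty cells with
$$G^{1000}<\max(M,N)\le Z\,.$$

\emph{Step 2: consequences of admissibility.} Let $q$ be a row of such a cell. Since $L$ divides $qm$ and $h(m)\le\log_2(2Z)\le H/2$, we have $h(q)\ge H/2$. By (A1), $\psi(q)\le Z^{-4}$. As $G\le Z$, it follows that
$$V\ge\frac{y_1}{\psi(q)bm}\ge\frac1{GZ\psi(q)}\ge\psi(q)^{-1/2}.$$
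Likewise $U\ge\psi(r)^{-1/2}$ for every column $r$. Now (A2) gives
\begin{equation}\label{e:spaced}
\|k\gamma\|\ge\max(\psi(q),\psi(r))^{1/2}\ge\max(1/U,1/V)\qquad\text{for }1\le k\le H^{\eps/2}.
\end{equation}
A resonant pair of the cell would have $B\le G\le H^{\eps/2}$, and then \eqref{e:res} would contradict \eqref{e:spaced}. Moreover $mn>1$, so no pair of the cell has $q=r$. Hence
$$K_\cC(q,r)=\one_{(um,vn)=1}\cdot y\sum_{j\ne0}S\big(j\psi(q)bm\cdot v\big)\,S\big(j\psi(r)an\cdot u\big)\,e\big(j\gamma(aun-bvm)\big).$$

\emph{Step 3: separation of variables.} Put
$$\Delta:=\min\big(\max(M,N),H^{\eps/2}\big)\ge G^{1000},\qquad J:=\lceil\Delta^{1/28}\rceil\,.$$
First truncate the series to $|j|\le J$. This changes each entry by $O(1/(Jy_*))=O(G/J)$. Next cut $[U,2U)$ and $[V,2V)$ into $J^2$ equal intervals each, and in the arguments of $S$ replace $u$ and $v$ by the left endpoints of their intervals. Since $tS'(t)$ is bounded, this changes each entry by $O(y/J)=O(G/J)$. By Lemma \ref{l:phi}, the factor multiplying the indicator function is now $O(G)$ for every row and column.

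Finally put $\ell=(um,vn)$ and replace $\one_{\ell=1}$ by $\sum_{d\mid\ell,\,d\le J}\mu(d)$, where $\mu$ is the M\"obius function. The error vanishes for $\ell\le J$ and is at most $\tau(\ell)$ otherwise. At most $4\tau(\ell)UM/\ell$ pairs $(u,m)$ satisfy $\ell\mid um$, and similarly for $(v,n)$. So this last change has squared Hilbert--Schmidt norm
$$\ll G^2\Omega\sum_{\ell>J}\frac{\tau(\ell)^4}{\ell^2}\ll G^2\Omega J^{-1/2}.$$
Altogether we have modified $\Lambda(\cC)$ by $O(GJ^{-1/4})$.

\emph{Step 4: the large sieve.} Fixing $j$, $d$ and the two intervals, we see that the modified matrix is a sum of $O(J^6)$ matrices of the form
$$y\,\phi_1(q)\phi_2(r)\,e(j\gamma aun)\,e(-j\gamma bvm)\,,\qquad|\phi_1|,|\phi_2|\le1\,.$$
Each has operator norm at most $G\|P_1\|_\op\|P_2\|_\op$, because apart from the factors $y,\phi_1,\phi_2$ it is a submatrix of the Kronecker product of
$$P_1=\big(e(j\gamma aun)\big)_{u\sim U,\,n\sim N}\qquad\text{and}\qquad P_2=\big(e(-j\gamma bvm)\big)_{m\sim M,\,v\sim V}\,.$$
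By symmetry assume $N\ge M$, so that $N\ge\Delta$. Trivially $\|P_2\|_\op^2\le MV$. Split the range of $n$ into $O(N\Delta^{-1/2})$ blocks of at most $\Delta^{1/2}$ consecutive integers. Since $|j|a\Delta^{1/2}\le\Delta\le H^{\eps/2}$, the points $j\gamma an$ in one block are $1/U$-spaced, by \eqref{e:spaced}. Applying the large sieve to each block gives $\|P_1\|_\op^2\ll UN\Delta^{-1/2}$. Hence
$$\Lambda(\cC)\ll G\big(J^{-1/4}+J^6\Delta^{-1/4}\big)\ll G\Delta^{-1/112}.$$
The sum of this over the remaining $M,N$ is $\ll G^{-7}+G(\log Z)^2H^{-\eps/224}\ll G^{-1}$.
\end{proof}

\subsection{Dense cells are rare}
Put $c:=\kappa/100$ and let $y_0>0$ be a sufficiently small constant.

\begin{lem}\label{l:rare}
Assume $y\le y_0$ and $y_*\ge y^{1+\kappa/2}$. Then the sum of $1/(ab)$ over the coprime pairs with $ab\le y^{-10}$ and $\delta(a,b)>y^c$ is $O(y^c)$.
\end{lem}

\begin{proof}
A pair of a cell has $D<4y\le D_0$ and $\min(\psi(q),\psi(r))\ge y^{1+\kappa/2}/\max(q',r')$. If it is ordinary, Definition \ref{d:res} therefore shows that
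\begin{equation}\label{e:NR}
\text{no fraction satisfies}\quad1\le B\le y^{-25c}\quad\text{and}\quad\Big|\gamma-\frac AB\Big|\le\frac{y^{1-25c}}{\max(q',r')}\,.
\end{equation}
Call an ordinary pair of a cell \emph{close} if $\|\gamma(q'-r')\|\le8y$. By Lemma \ref{l:phi}, all other entries of $K_\cC$ have modulus at most $y$. So if $\delta(a,b)>y^c$, some cell attached to $(a,b)$ has at least $y^c\Omega/2$ close pairs. For this cell put $X=aUN$ and $Y=bVM$, so that $X\le q'<4X$ and $Y\le r'<4Y$.

\emph{Case 1: $\max(X,Y)>y^{-30}$.} By symmetry assume $X\ge Y$. Then $UN>y^{-20}$. For some $(v,m)$ there are at least $y^cUN/2$ pairs $(u,n)$ such that $\gamma aun$ lies in an arc of length $16y$. Lemma \ref{l:rec2} gives $k\ll y^{-3c}$ with $\|ka\gamma\|\ll y^{1-6c}/(UN)$. So there is a reduced fraction with
$$B\mid ka\,,\qquad|\gamma-A/B|\ll y^{1-6c}/X\,.$$
By \eqref{e:NR} we have $B>y^{-25c}$. We also have $B\le y^{-11}$ and $|\gamma-A/B|\le y^{30}$. At most one fraction has these last two properties, so $B$ depends only on $y$. Thus $a$ is a multiple of $B/(B,k)\gg y^{-22c}$, for one of $O(y^{-3c})$ values of $k$. The pairs $(a,b)$ in this case contribute $\ll y^{19c}(\log y)^2$.

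\emph{Case 2: $\max(X,Y)\le y^{-30}$.} Let $\cS$ be the set of all $(q',r')$ coming from close pairs of cells with $\max(X,Y)\le y^{-30}$, for any $L,a,b$. Since $ab\Omega=XY$, each $(a,b)$ in this case satisfies
$$\frac{y^c}{2ab}\le\sum_{\substack{u,m,v,n\\(aun,\,bvm)\in\cS}}\frac{16}{aun\cdot bvm}\,.$$
By the divisor bound, these pairs contribute
\begin{equation}\label{e:S}
\ll y^{-3c/2}\sum_{(q',r')\in\cS}\frac1{q'r'}\,.
\end{equation}
By symmetry it is enough to consider $q'>r'$. Fix $r'$ and a power of two $J$. We claim that at most $y^{3c}J$ integers $q'$ satisfy $r'<q'\le J<2q'$ and $(q',r')\in\cS$. Otherwise, counting also $j=r'$, there would be at least $\max(2,y^{3c}J)$ integers $1\le j\le J$ with $\|\gamma(j-r')\|\le8y$. Lemma \ref{l:rec} would give $k\le2y^{-3c}$ with $\|k\gamma\|\ll y^{1-6c}/J$, contrary to \eqref{e:NR}. Hence the sum in \eqref{e:S} is $\ll y^{3c}(\log y)^2$, and the lemma follows.
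\end{proof}

\subsection{Proof of Proposition \ref{p:cov}}
By Theorem \ref{t:sep} and Minkowski's inequality,
$$[T]\le\sum_{y_1,y_2\in2^\Z}\Sigma(y_1,y_2)^{1/s}\,,\qquad\text{where}\quad\Sigma(y_1,y_2):=\sum_{(a,b)=1}\rho(ab)\sup_L\,[T_{y_1,y_2}]^s\,.$$
Note that $G\le2ab\max(y,y^{-1})^2\,y/y_*$ and $G^{-1}\le y$. Lemmata \ref{l:cell} and \ref{l:scales}, with $\eta$ small compared to $\nu$, give
$$\Sigma(y_1,y_2)\ll y^{-\nu s}\max(y,y^{-1})^{\nu/5}\Big(\frac{y_*}y\Big)^{3/4}\sum_{(a,b)=1}\frac{\delta(a,b)^{1/2}+\min(1,y)}{(ab)^{1+9\nu/10}}\,.$$
The last sum is always $O(1)$. We claim that
\begin{equation}\label{e:Sigma}
\Sigma(y_1,y_2)\ll\min(y^{\nu/2},y^{-\nu})\,(y_*/y)^{1/2}.
\end{equation}
If $y>y_0$ this is clear from $s>2$. If $y\le y_0$, then $s\le4$ shows that it is enough to gain a factor $y^{5\nu}$.
\begin{itemize}
\item When $y_*<y^{1+\kappa/2}$, the gain comes from $(y_*/y)^{1/4}\le y^{\kappa/8}$.
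\item Otherwise it comes from the sum over $(a,b)$. The terms with $ab>y^{-10}$ contribute $O(y^{5\nu})$. The others contribute $O(y^{c/2})$ by Lemma \ref{l:rare}, and $c/2\ge5\nu$.
\end{itemize}
This proves \eqref{e:Sigma}. The $s$-th root of its right-hand side is summable over $y_1,y_2\in2^\Z$. \qed

\section{Full measure and the number of solutions}\label{s:full}

\subsection{Removing the resonant overlaps}
In this subsection $(\psi,\gamma)$ is admissible and $\kappa=D_0=\frac1{100}$. We restrict the numerators in a way adapted to the shift, an idea going back to \cite{sch} and used in \cite{ct} and \cite{bhv}.

If $0<\psi(q)\le D_0$, there is at most one reduced fraction with
$$1\le B\le\psi(q)^{-\kappa}\,,\qquad|\gamma-A/B|\le\psi(q)^{1-\kappa}.$$
When it exists we call it the \emph{approximant} of $q$ and put
$$E_q^*:=\big\{x\in\T\;\big|\;|qx-\gamma-k|<\psi(q)\text{ for some }k\in\Z\text{ with }(Bk+A,q)\le B\big\}\,.$$
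For all other $q$ put $E_q^*:=E_q$.

\begin{lem}\label{l:disj}
If $(q,r)$ is resonant, then $E_q^*\cap E_r^*=\emptyset$.
\end{lem}

\begin{proof}
Since $D\ge\max(\psi(q),\psi(r))$, the fraction $A/B$ of Definition \ref{d:res} is the approximant of both $q$ and $r$. Suppose $x\in\R$ represents a point of both sets, with numerators $k$ and $l$. Then $|r'(k+\gamma)-q'(l+\gamma)|<2D$. We also have $|\gamma-A/B|\,|q'-r'|\le D^{1-\kappa}$. Therefore
$$|r'(Bk+A)-q'(Bl+A)|<3D^{1-2\kappa}<1\,,$$
so $r'(Bk+A)=q'(Bl+A)$. It follows that $q'$ divides $(Bk+A,q)$ and $r'$ divides $(Bl+A,r)$. Thus $q',r'\le B$. Reducing the same equality modulo $B$ gives $q'\equiv r'$. Hence $q'=r'$, which contradicts $q\ne r$.
\end{proof}

\begin{lem}\label{l:dens}
One has $\lambda(E_q^*)\gg\psi(q)$, and $\lambda(E_q^*\cap I)=\lambda(E_q^*)\big(\lambda(I)+O(\tau(q)^2/q)\big)$ for every arc $I$.
\end{lem}

\begin{proof}
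We may assume that $q$ has an approximant. Then $\|B\gamma\|<\psi(q)^{1/2}$, so (A2) gives $h(q)\le H_0:=\max(h_0,B^{1/\eps})$.

Take $k$ uniformly at random modulo $q$ and put $g=(Bk+A,q)$. The valuations $v_p(g)$ are independent, and $p^i$ divides $g$ with probability at most $p^{-i}$. Let $z=B^{c_0}$, with $c_0>0$ a small absolute constant. The logarithm of the $z$-smooth part of $g$ has mean at most $\sum_{p\le z}\log p/(p-1)\le\frac12\log B$. So this part is at most $B$ with probability at least $\frac12$. Hence the probability $w$ that $g\le B$ satisfies
$$w\ge\frac12\prod_{p\mid q,\,p>z}\Big(1-\frac1p\Big)\gg1\,.$$
Indeed, the primes in $(z,H_0^2]$ have bounded sum of reciprocals by Mertens' theorem, and for the larger primes dividing $q$ this sum is at most $h(q)/H_0\le1$. As $\lambda(E_q^*)=2w\psi(q)$, the first claim follows.

By M\"obius inversion, the indicator function of $g\le B$ is a signed sum of at most $\tau(q)^2$ indicator functions of residue classes for $k$. So it has sum $wJ+O(\tau(q)^2)$ over any $J$ consecutive integers, which gives the second claim.
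\end{proof}

\subsection{The divergence theorem}

\begin{thm}\label{t:main}
If $(\psi,\gamma)$ is admissible and $\sum\psi(q)=\infty$, then $\lambda(W(\psi,\gamma))=1$.
\end{thm}

\begin{proof}
Choose finite subsets $\cQ_i$ of the support of $\psi$ with $\min\cQ_i\to\infty$ and $1\le\psi(\cQ_i)\le2$. Put $F_i:=\sum_{q\in\cQ_i}\one_{E_q^*}$. Resonant pairs contribute nothing to $\int F_i^2$, by Lemma \ref{l:disj}. For the other pairs we enlarge $E_q^*$ to $E_q$. By \eqref{e:overlap} and Proposition \ref{p:cov},
$$\int F_i^2\,d\lambda\le2\psi(\cQ_i)+4\psi(\cQ_i)^2+4|T(\cQ_i,\cQ_i)|\ll1\,.$$
By Lemma \ref{l:dens}, the functions $f_i:=F_i/\int F_i$ are therefore bounded in $L^2(\T)$, and $\int_If_i\to\lambda(I)$ for every arc $I$. So $f_i$ converges weakly to $1$. For any $Q$, the functions $f_i$ eventually vanish on the complement of $\bigcup_{q\ge Q}E_q$. Hence this complement is null.
\end{proof}

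\subsection{Non-Liouville shifts}
An irrational $\gamma$ is non-Liouville if $\|n\gamma\|\gg n^{-\omega}$ for some $\omega\ge1$ and all $n\ge1$.

\begin{thm}\label{t:count}
Let $\gamma$ be a non-Liouville irrational. Assume that $\psi$ satisfies \eqref{e:decay} for all large $q$ and has divergent sum. Then \eqref{e:count} holds for every $\eta>0$ and almost every $x$, with an implied constant depending on $x,\eta,\psi,\gamma$.
\end{thm}

\begin{proof}
We may take $\eps\le1$. Condition (A1) follows from $h(q)\le\log q$. Condition (A2) follows from (A1), because $\|n\gamma\|\gg h(q)^{-\omega}$ for $n\le h(q)$. So $(\psi,\gamma)$ is admissible.

Take $\kappa=\min(\frac1{100},\frac1{2\omega})$. By \eqref{e:res}, a resonant pair would satisfy $D^{1/2}\ll\|B\gamma\|\le D^{1-2\kappa}$. Hence there are no resonant pairs if $D_0$ is small enough. Now \eqref{e:overlap} and Proposition \ref{p:cov} give
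\begin{equation}\label{e:var}
\int\Big(\sum_{q\in\cQ}\big(\one_{E_q}-2\psi(q)\big)\Big)^2d\lambda\ll\psi(\cQ)+\psi(\cQ)^{2\theta}
\end{equation}
for every finite $\cQ$, with $\theta>\frac12$ as close to $\frac12$ as we like.

We conclude by the usual dyadic argument (see \cite[Chapter 1]{har}). Let $Q_0=0$ and let $Q_j$ be the least $Q$ with $\Psi(Q)\ge j$. Let $R_k(x)$ be the sum of the integrands in \eqref{e:var} over all the sets $\cQ=(Q_{t2^i},Q_{(t+1)2^i}]$ with $i,t\ge0$ and $(t+1)2^i\le2^k$. Then $\int R_k\ll k2^{2\theta k}$. By Borel--Cantelli, for almost every $x$ we have $R_k(x)\le k^32^{2\theta k}$ for all large $k$. If $j\le2^k$, then $(0,Q_j]$ is a disjoint union of at most $k+1$ of these sets. By Cauchy--Schwarz, the error in \eqref{e:count} at $Q=Q_j$ is $O(k^22^{\theta k})$. Both the counting function and $\Psi$ are non-decreasing, and $\Psi(Q_j)=j+O(1)$, so the formula holds for all $Q$.
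\end{proof}

\section{The exceptional shifts}\label{s:sharp}

The counterexamples below are built from blocks. Suppose that for every $F\ge2$ we can define $\psi$ on a finite set $\cQ$ of arbitrarily large integers so that
\begin{equation}\label{e:block}
\psi(\cQ)\ge1\qquad\text{and}\qquad\lambda\Big(\bigcup_{q\in\cQ}E_q\Big)\le\frac{16}F\,.
\end{equation}
Take disjoint blocks with $F=2,4,8,\dots$ and put $\psi=0$ elsewhere. Then $\sum\psi(q)$ diverges, while $W(\psi,\gamma)$ is null by Borel--Cantelli.

\subsection{The classification}

\begin{thm}\label{t:class}
Let $\gamma\in\R$ and $0<\alpha\le1$. The following are equivalent:
\begin{enumerate}
\item $\lambda(W(\psi,\gamma))=1$ for every $\psi$ with $\psi(q)=O(q^{-\alpha})$ and $\sum\psi(q)=\infty$;
\item there is $C>0$ such that, for all large $n$, inequality \eqref{e:D1} holds if $\alpha<1$ and inequality \eqref{e:D2} holds if $\alpha=1$.
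\end{enumerate}
\end{thm}

\subsubsection{Proof that (2) implies (1)}
Condition (2) forces $\gamma$ to be irrational, so the finitely many small $n$ play no role in (A2). We may assume $C\ge1$, and we take $\eps=1/(2C)$. Condition (A1) follows from $h(q)\le\log q$.

Let $\alpha<1$. For large $q$ and $n\le h(q)^\eps$ we have $\|n\gamma\|\ge\exp(-\sqrt{\log q})\ge\psi(q)^{1/2}$. So Theorem \ref{t:main} applies.

Let $\alpha=1$. We have $e^{h(q)}=\sum_{d\mid q}f(d)$, where $f$ is multiplicative, supported on square-free integers, and $0\le f(p)\ll p^{-1/2}$. Since $\sum f(d)/d$ converges, $\sum_{q\le X}e^{h(q)}\ll X$. Therefore
$$\sum_{\substack{q\ge3\\h(q)>2\log\log q}}\frac1q\le\sum_{q\ge3}\frac{e^{h(q)}}{q(\log q)^2}<\infty\,.$$
We can thus set $\psi(q)=0$ for these $q$ without affecting divergence. For the other large $q$ and $n\le h(q)^\eps$ we have $\|n\gamma\|\ge\exp(-\exp\sqrt{2\log\log q})\ge\psi(q)^{1/2}$. Theorem \ref{t:main} applies again. \qed

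\subsubsection{Proof that (1) implies (2)}
We refine the construction of \cite{chpr}, where primes are grouped in pairs of similar size, by requiring the primes in each group to be congruent modulo a good denominator for $\gamma$.

Assume (2) fails. Fix an integer $F\ge2$ and let $C$ be large in terms of $F$. There are arbitrarily large $B$, and integers $A$, such that $|\gamma-A/B|$ is less than $\exp(-B^C)$ if $\alpha<1$ and less than $\exp(-\exp(B^C))$ if $\alpha=1$. Put $z=B^{C/2}$ and $R=4^z$.

Arrange the primes in $(B^2,z]$ in disjoint groups of $F$ elements, so that the primes of a group lie in one dyadic interval and in one class modulo $B$. This can be done leaving out at most $FB$ primes in each dyadic interval. The primes left out have sum of reciprocals $O(F/B)$, so the grouped ones have sum of reciprocals $\log C+O(1)$. Let $\Pi\le R$ be their product. Let $\cT$ be the set of products of one prime from each group. Every $t\in\cT$ satisfies
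$$\sum_{p\mid t}\frac1p\ge\frac{\log C+O(1)}{2F}\ge\log F\,,\qquad\text{hence}\quad\varphi(t)\le\frac tF\,.$$

For each $t\in\cT$ consider the $t$ points $\xi=(Bk+A)/(Bt)$ of $\T$, that is, the solutions of $t\xi=A/B$. Let $\Xi$ be the union of these sets. Suppose a prime $p$ divides $(Bk+A,t)$ and let $\tilde p$ be any prime of its group. Since $\tilde p\equiv p\pmod B$, the point $\xi$ also solves $(t\tilde p/p)\xi=A/B$. So it arises from at least $F$ elements of $\cT$. For each $t$, only $\varphi(t)$ points have $(Bk+A,t)=1$. Therefore
\begin{equation}\label{e:Xi}
|\Xi|\le\frac2F\sum_{t\in\cT}t\,.
\end{equation}

For $v\equiv1\pmod\Pi$ and $t\in\cT$ the integers $vt$ are distinct and exceed $B$. Put
$$c_v:=(vR)^{-\alpha}R^{-2}\,,\qquad\psi(vt):=c_vt\le(vt)^{-\alpha}.$$
The mass $\sum_t\psi(vt)$ lies between $v^{-\alpha}R^{-3}$ and $1$. Take $v=1,1+\Pi,1+2\Pi,\dots$ until the total mass first reaches $1$, and let $\cQ$ be the resulting set of integers $vt$. Then $1\le\psi(\cQ)\le2$. The last $v$ is at most $R^{O_\alpha(1)}$ if $\alpha<1$ and at most $\exp(O(R^4))$ if $\alpha=1$. Since $B^C=z^2$, in both cases all these $v$ satisfy $|\gamma-A/B|\le c_v$ when $B$ is large.

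It follows that $x\in E_{vt}$ puts $vx$ within $2c_v$ of $\Xi$. Multiplication by $v$ preserves $\lambda$, so \eqref{e:Xi} gives
$$\lambda\Big(\bigcup_{t\in\cT}E_{vt}\Big)\le4c_v|\Xi|\le\frac8F\sum_{t\in\cT}\psi(vt)\,.$$
Summing over $v$ yields \eqref{e:block}, with $\psi(q)\le q^{-\alpha}$. So (1) fails. \qed

\subsection{Logarithmic decay is never enough}
The following is a quantitative variant of the examples in \cite{ram}.

\begin{prop}\label{p:log}
For every $\gamma\in\R$ and $\beta>0$ there is $\psi$ such that $\psi(q)\le(\log q)^{-\beta}$ for $q\ge3$, the series $\sum\psi(q)$ diverges and $\lambda(W(\psi,\gamma))=0$.
\end{prop}

\begin{proof}
Fix integers $F\ge2$ and $Q\ge3$, let $z$ be large and put $L=Q\cdot F!\prod_{F<p\le z}p$. Let $m_0$ run over the square-free products of primes in $(F,z]$ having exactly $\lceil2\beta+2\rceil$ prime factors above $\sqrt z$. Then $m_0\ge z^{\beta+1}$, and $\sum1/m_0\to\infty$ as $z\to\infty$.

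By Dirichlet's theorem, each $m_0$ has a multiple $m=km_0$ with $1\le k\le F$ and $\|m\gamma\|\le1/F$. These $m$ are distinct divisors of $L$. Let $\cQ$ consist of the integers $L/m\ge Q$, and put $\psi(L/m)=1/(Fm)$. For large $z$ we have $\psi(\cQ)\ge1$ and $\log L\le2z$, so that $\psi(q)\le z^{-\beta-1}\le(\log q)^{-\beta}$ on $\cQ$. Finally, $x\in E_{L/m}$ implies $\|Lx\|<2/F$. This gives \eqref{e:block}.
\end{proof}

\subsection{Two questions}
When $\gamma$ fails condition (2) of Theorem \ref{t:class}, our results do not decide the measure of $W(\psi,\gamma)$ for every polynomially decaying $\psi$. The proofs suggest that the only obstruction comes from exact coincidences among the points $(Bk+A)/(Bq)$. Let $\gamma_q$ be a fraction of least denominator within $\psi(q)$ of $\gamma$.
\begin{itemize}
\item[({\bf Q1})] Assume $\psi(q)=O(q^{-\alpha})$ for some $\alpha>0$. Is it true, for every $\gamma$, that $W(\psi,\gamma)$ has full measure if and only if
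$$\sum_{\xi\in\mathbb Q/\Z}\sup\Big\{\frac{\psi(q)}q\;\Big|\;\psi(q)>0\text{ and }q\xi\equiv\gamma_q\bmod1\Big\}=\infty\,?$$
\end{itemize}
Here an empty supremum is $0$. For $\gamma=0$ this is Catlin's criterion, proved in \cite{km}.

A small gap also remains between Theorem \ref{t:count} and Proposition \ref{p:log}.
\begin{itemize}
\item[({\bf Q2})] For a non-Liouville $\gamma$, what is the slowest decay of $\psi$ which guarantees \eqref{e:K}?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{ahr} D.~Allen, M.~Hauke-Treuer and F.~A.~Ram\'irez, \emph{The inhomogeneous Khintchine theorem in dimension two}, arXiv:2605.19582.
\bibitem{bhv} V.~Beresnevich, M.~Hauke and S.~Velani, \emph{Borel--Cantelli, zero-one laws and inhomogeneous Duffin--Schaeffer}, preprint (2024).
\bibitem{chpr} S.~Chow, M.~Hauke, A.~Pollington and F.~A.~Ram\'irez, \emph{General Duffin--Schaeffer-type counterexamples in diophantine approximation}, arXiv:2504.16565.
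\bibitem{ct} S.~Chow and N.~Technau, \emph{Littlewood and Duffin--Schaeffer-type problems in diophantine approximation}, Mem. Amer. Math. Soc. 296 (2024).
\bibitem{ds} R.~J.~Duffin and A.~C.~Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.
\bibitem{gt} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.
\bibitem{gw} B.~Green and A.~Walker, \emph{Extremal problems for GCDs}, Combin. Probab. Comput. 30 (2021), 922--929.
\bibitem{har} G.~Harman, \emph{Metric number theory}, Oxford University Press, 1998.
\bibitem{hvw} M.~Hauke, S.~Vazquez Saez and A.~Walker, \emph{Proving the Duffin--Schaeffer conjecture without GCD graphs}, arXiv:2404.15123.
\bibitem{hr} S.~M.~Hesseling and F.~A.~Ram\'irez, \emph{Duffin--Schaeffer examples, real residue systems, and Bohr-set primes}, with an appendix by M.~Hauke, arXiv:2602.23511.
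\bibitem{kim} S.~Kim, \emph{Khintchine's theorem for inhomogeneous simultaneous approximation with polynomial decay}, arXiv:2604.22689.
\bibitem{km} D.~Koukoulopoulos and J.~Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.
\bibitem{mv} H.~L.~Montgomery and R.~C.~Vaughan, \emph{The large sieve}, Mathematika 20 (1973), 119--134.
\bibitem{oai} OpenAI, \emph{The weak inhomogeneous Duffin--Schaeffer conjecture}, preprint, 25 September 2026, \texttt{github.com/openai/math}.
\bibitem{ram} F.~A.~Ram\'irez, \emph{Counterexamples, covering systems, and zero-one laws for inhomogeneous approximation}, Int. J. Number Theory 13 (2017), 633--654.
\bibitem{sch} W.~M.~Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. 110 (1964), 493--518.
\bibitem{sz} P.~Sz\"usz, \emph{\"Uber die metrische Theorie der Diophantischen Approximation}, Acta Math. Acad. Sci. Hungar. 9 (1958), 177--193.
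\bibitem{yu} H.~Yu, \emph{On the metric theory of inhomogeneous Diophantine approximation: an Erd\H os--Vaaler type result}, J. Number Theory 224 (2021), 243--273.
\end{thebibliography}

\end{document}
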